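\documentclass[11pt,notitlepage]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
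\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\spa}{Spa}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Testing crystallinity of $p$-adic local systems at one point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety with good reduction over a $p$-adic field $K$. Diao and Yao proved that a semistable local system on $X$ which is crystalline at one rational point is crystalline. We remove the semistability hypothesis by choosing the point well. There is a closed point $x$, depending only on the model of $X$, such that every $p$-adic local system that is crystalline at $x$ is crystalline on all of $X_{K(x)}$. There is no restriction on the rank, the Hodge--Tate weights, or $p$. On a curve of genus $g$, any tamely ramified point with regular closure and ramification index at least $2g$ has this property, and the bound $2g$ is sharp. We also characterize crystalline local systems on any smooth formal scheme by one stalk and the convergence of the connection on one residue polydisc. The main tool is a maximum principle for the growth of de Rham periods.
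\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\large Introduction}

\subsection*{\large Main results on test points}

Let $K$ be a complete discretely valued extension of $\Q_p$, with ring of integers $\mO_K$, uniformizer $\varpi$ and perfect residue field $k$. By a theorem of Liu and Zhu \cite{LZ}, a $p$-adic local system on a connected smooth rigid space over $K$ is de Rham once it is de Rham at one classical point. For crystalline local systems, the following is known.

\begin{theorem*}[Diao--Yao {\cite[Theorem 1.1]{DY}}]
Let $X$ be the generic fiber of a smooth connected $p$-adic formal scheme over $\mO_K$. A \emph{semistable} local system on $X$ which is crystalline at one point of $X(K)$ is crystalline.
\end{theorem*}

Semistability is still a condition on the whole of $X$. Guo and Yang \cite{GY} show that it can be checked on the set of all classical points, or on an ``effective'' subset, such as the set of points lying over a Zariski dense subset of the special fiber. Our main result says that on a projective variety a single point is enough, and that the same point serves all local systems.

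Call a $p$-adic Galois representation \emph{tamely semistable} if it becomes semistable over a finite, at most tamely ramified, extension.

\begin{theorem}\label{thm:main}
Let $\mX$ be a smooth projective $\mO_K$-scheme with geometrically connected generic fiber $X$. There is a closed point $x\in X$, with $K(x)/K$ at most tamely ramified, such that the following hold for every \'etale $\Z_p$-local system $\L$ on $X$.
\begin{enumerate}
\item If $\L$ is crystalline (resp.\ semistable) at $x$, then $\L$ is a crystalline (resp.\ semistable) local system on $X_{K(x)}$.
\item More generally, suppose that $\L$ is tamely semistable at $x$. If $\L$ is crystalline (resp.\ semistable) at some closed point $x_0$, then it is crystalline (resp.\ semistable) on $X_{K(x_0)}$.
\end{enumerate}
\end{theorem}

For $x_0\in X(K)$, part (2) is the projective case of the theorem of Diao--Yao, with ``semistable on $X$'' weakened to ``tamely semistable at $x$''. We call a point with these properties a \emph{test point}.

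\begin{remark}
Diao and Yao also treat a conjecture of Shankar on potential crystallinity \cite[Theorem 1.5]{DY}, where the field extension may depend on the point. They observe that crystallinity at an arbitrary point does not make $\L$ crystalline over one finite extension of $K$ \cite[Remarks 1.15 and 5.11]{DY}. Theorem \ref{thm:main} shows that crystallinity at a test point does. We do not use \cite[Theorem 1.5]{DY}. Nor do we use the relative monodromy theorems of \cite{DMY,Du}, which give semistability on a cover of $X$.
\end{remark}

On curves we have a sharp numerical criterion. For a closed point $x\in X$ with specialization $\bar x$, let $e(x)$ be the ramification index of $K(x)/K$, and define the integer $\mu(x)\in[1,e(x)]$ by
\[
\fm_{\mX,\bar x}\cdot\mO_{K(x)}=\fm_{K(x)}^{\mu(x)}.
\]
Thus $\mu(x)=1$ if the closure of $x$ in $\mX$ is regular.

\begin{theorem}\label{thm:curves}
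Suppose that $X$ is a curve of genus $g$. Let $\Sigma$ be a nonempty finite set of closed points with distinct specializations, such that $p\nmid e(x)\mu(x)$ for all $x\in\Sigma$ and
\begin{equation}\label{eq:count}
\sum_{x\in\Sigma}[k(\bar x):k]\Big(\frac{e(x)}{\mu(x)}-1\Big)>2g-2 .
\end{equation}
Then the conclusion of Theorem \ref{thm:main}(2) holds for every $\L$ that is tamely semistable at the points of $\Sigma$. In particular, every closed point $x$ with regular closure, $p\nmid e(x)$ and $e(x)\ge 2g$ is a test point.
\end{theorem}

For each $g\ge1$ and each $p\nmid 2(2g-1)$, we construct a point with regular closure and $e(x)=2g-1$ which is not a test point. So the inequality (\ref{eq:count}) is optimal. The condition $p\nmid e(x)\mu(x)$ cannot be dropped. Neither can properness: on the closed unit disc, no finite set of points suffices. These examples are in \S\ref{sec:examples}.

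Applied to local systems with finite monodromy, Theorem \ref{thm:main} also has consequences away from $p$.

\begin{corollary}\label{cor:pi1}
Let $x$ be a test point, and let $x_0$ be a closed point with $K(x_0)/K$ unramified.
\begin{enumerate}
\item The kernel of $\pi_1(X)\to\pi_1(\mX)$ is generated, as a closed normal subgroup, by the inertia group at $x_0$ and the wild inertia group at $x$.
\item An abelian scheme over $X$ with good reduction at $x_0$ and semistable reduction at $x$ has good reduction at every closed point.
\end{enumerate}
\end{corollary}

By (1), the hypothesis $p\nmid|\GL_d(\mathbb F_l)|$ in the $l$-adic rigidity result of Oswal--Shankar--Zhu, recalled in \cite[\S1]{DY}, may be replaced for projective $\mX$ by tameness at $x$. Part (2) should be compared with \cite[Corollary 1.2]{DY}, where all fibers are assumed semistable.

\subsection*{\large Main results on connections}

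The proofs pass through the bundle with connection $(E,\nabla)=D_\dR(\L)$. Write $|\varpi|^{\rho(\L)}$ for its generic radius of convergence, so that $\rho(\L)\ge 0$ (see \S\ref{ss:radius}). The next theorem says exactly what must be added to crystallinity at an \emph{arbitrary} rational point.

\begin{theorem}\label{thm:connection}
Let $\fX$ be a smooth connected $p$-adic formal scheme over $\mO_K$ with generic fiber $X$. Let $\L$ be a local system which is crystalline (resp.\ semistable) at some $x_0\in X(K)$. The following are equivalent.
\begin{enumerate}
\item $\L$ is crystalline (resp.\ semistable).
\item $E$ has a basis of horizontal sections on one residue polydisc.
\end{enumerate}
If $\fX$ is the completion of a smooth projective scheme $\mX$, they are also equivalent to
\begin{enumerate}
\item[(3)] $\rho(\L)\le 1$.
\end{enumerate}
If, in addition, $K$ has absolute ramification index at most $p-1$, they are equivalent to
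\begin{enumerate}
\item[(4)] $(E,\nabla)$ extends to a coherent sheaf with connection on $\mX$.
\end{enumerate}
\end{theorem}

The equivalence of (1) and (2) follows from the descent method of \cite{GY}. The implication from (3) and Theorem \ref{thm:curves} need the global argument that we now describe.

\subsection*{\large Growth of periods}

Let $X$ be a curve with a coordinate $t$. Evaluating the de Rham comparison isomorphism at a point $z$ requires a lift of $t(z)$ to $B_\dR^+$. Following Colmez \cite{Co}, who treated the case of a point, we measure how fast the resulting periods grow modulo $\Fil^n$ as $n\to\infty$. We show that this growth obeys a maximum principle in $z$. Two lifts are related by the Taylor series of $\nabla$, and lifts coming from $\mX$ agree modulo $\varpi$. Hence, on a proper curve, any bound on the growth rate that exceeds $\rho(\L)-1$ propagates from a small disc to all of $X$.

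Now suppose that $\rho(\L)>0$ and that $\L$ is tamely semistable at $t=\varpi^{1/e}$. The $e$ conjugates of this point lie in $e$ different directions from the Gauss point of $\{|t|\le|\varpi|^{1/e}\}$. We compare the lifts coming from $\mX$ with a lift adapted to all these conjugates. The result is that the logarithm of the radius of convergence has slope at least $e-1$ as one enters the residue disc. But these slopes add up to at most $2g-2$.

Detecting ramification on curves tangent to a divisor is a classical idea for a given finite cover; see for instance \cite{KS}. Here the order of tangency is bounded independently of the local system. We do not know whether projectivity can be weakened to properness in dimension at least two.

\subsection*{Conventions}
A local system is an \'etale $\Z_p$-local system. Crystalline and semistable local systems are as in \cite{DY,GY}. A connection is \emph{trivial} if it has a basis of horizontal sections. The valuation $v$ is normalized by $v(\varpi)=1$, and $v_z$ denotes the valuation at a rank one point $z$. The valuation of a matrix is the minimum over its entries. We write $C$ for a completed algebraic closure of $K$, and $\breve K$ for the completed maximal unramified extension.

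\section{\large Convergent local systems}\label{sec:convergent}

In this section we prove the first part of Theorem \ref{thm:connection}. Let $\fX$ be a smooth connected $p$-adic formal scheme over $\mO_K$, with generic fiber $X$ and special fiber $\fX_s$. Let $\zeta\in X$ be the Shilov point, which lies over the generic point of $\fX_s$.

\subsection{Results from the literature}
We use the following theorems.
\begin{enumerate}
\item[(R1)] If $\L$ is de Rham at one classical point, then it is de Rham. The bundle $E=D_\dR(\L)$ and the isomorphism $E\otimes\OB_\dR\cong\L\otimes\OB_\dR$ are compatible with pullback \cite{LZ,Sch}.
\item[(R2)] $\L$ is semistable if and only if it is semistable at all classical points \cite[Theorem 1.1]{GY}, if and only if it is semistable at $\zeta$ \cite{DLMS}.
\item[(R3)] If $\L$ is de Rham, it becomes semistable over a finite extension of the completed residue field at $\zeta$ \cite{Oh}.
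\item[(R4)] A semistable $\L$ has an associated $F$-isocrystal $\mE_\st(\L)$ on $\fX_s$, whose realization on $X$ is $E$. On a point it is Fontaine's $D_\st$. It is functorial for morphisms of smooth formal schemes over the rings of integers of finite extensions of $K$ \cite[\S1.3]{GY}.
\item[(R5)] Let $\L$ be de Rham on the circle $\spa K\langle T^{\pm1}\rangle$, with $E$ trivial. Then, after a finite extension of $K$, $\L$ is horizontal semistable, that is, admissible for the period ring $B_\st^\nabla$ of the circle \cite[\S1]{Sh}.
\end{enumerate}

We apply (R4) as in \cite[\S1.4]{GY}. Suppose that $k$ is algebraically closed, that $\L$ is semistable, and that a finite group acts on $(\fX,\L)$ and acts trivially on $\fX_s$. The action on $K$ may be nontrivial. Then the group acts on $\mE_\st(\L)$. For a classical point $y$, the stabilizer of $y$ acts on the fiber at $\bar y$ through its usual action on $D_\st(\L|_y)$. As $\fX_s$ is connected, an element which acts trivially on one fiber acts trivially on all fibers.

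\subsection{The radius of convergence}\label{ss:radius}
Let $\L$ be de Rham. On an affine open of $\fX$ with \'etale coordinates $t_1,\dots,t_m$, choose sections $\be$ of $E$ forming a basis at $\zeta$. Define the \emph{Taylor coefficients} $G_i$, for multi-indices $i$, and the number $\rho(\L)$ by
\[
\frac{\nabla(\partial)^i}{i!}\,\be=\be\, G_i,\qquad
\rho(\L)=\max\Big\{0,\ \limsup_{|i|\to\infty}\frac{-v_\zeta(G_i)}{|i|}\Big\}.
\]
Since $v_\zeta$ gives the supremum norm on each affine chart, $\rho(\L)$ is the least $s\ge0$ such that $E$ is trivial on every open polydisc of radius $|\varpi|^s$ in $X_\Omega$, for every complete extension $\Omega/K$. In particular it is independent of the choices, and the radius $|\varpi|^{\rho(\L)}$ is unchanged by extension of $K$. We call $\L$ \emph{convergent} if $\rho(\L)=0$. The following is a form of Dwork's transfer principle.

\begin{lemma}\label{lem:transfer}
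If $E$ is trivial on one residue polydisc, then $\L$ is convergent.
\end{lemma}

\begin{proof}
After extending $K$, center the coordinates in this polydisc. Let $z_s$ be its Gauss point of radius $|\varpi|^s$, for $s>0$. Fix one coordinate, and let $G_i$ ($i\ge0$) be the Taylor coefficients in that direction. The Dwork--Robba estimate \cite[Chapter IV]{DGS}, applied on the generic disc at $z_s$, gives
\[
v_{z_s}(G_i)\ge -si-c\log i+\min_{0\le j<\mathrm{rk}\,E}\big(sj+v_{z_s}(j!\,G_j)\big)\qquad(i\ge1),
\]
with $c$ independent of $s$ and $i$. Letting $s\to0$ gives $v_\zeta(G_i)\ge-c\log i-c'$. By the Leibniz rule, a bound of the same shape holds for multi-indices.
\end{proof}

\subsection{Descent from a cover}
The following lemma is a variant of the construction of covers in \cite{GY}.

\begin{lemma}\label{lem:cover}
Assume $k=\bar k$ and let $\L$ be de Rham. There exist a connected affine $\fU$ \'etale over $\fX$, a finite Galois extension $K'/K$, a connected smooth $\fY$ over $\mO_{K'}$, and a finite map $\fY\to\fU_{\mO_{K'}}$, such that:
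\begin{enumerate}
\item the map of generic fibers $Y\to U$ is a Galois \'etale cover whose group $I$ acts trivially on $\fY_s$, and $I'=\Gal(Y/U_{K'})$ is a $p$-group;
\item $\L|_Y$ is semistable;
\item some point $y\in Y$ above a point of $U(K)$ is fixed by $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the completed residue field at $\zeta$. By (R3) and Epp's theorem \cite{Epp}, there are finite Galois extensions $H'/H$ and $K'/K$, with $K'\subset H'$, such that $\L$ is semistable over $H'$ and $H'/K'$ has ramification index one. Let $I$ be the inertia group of $H'/H$. The inertia group $I'$ of $H'/HK'$ is a $p$-group, since this extension has ramification index one.

The unramified extension $(H')^I/H$ is realized by an \'etale $\fU\to\fX$. The local ring of $\fU$ at its generic point is a henselian discrete valuation ring with completion $\mO_{(H')^I}$. So, after shrinking $\fU$, the rings $\mO_{(H')^J}$ for subgroups $J\subset I$ spread out to finite maps $\fY_J\to\fU$, and $\fY=\fY_{\{1\}}$ is smooth over $\mO_{K'}$ and satisfies (1). Then (2) follows from (R2).

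Shrink $\fU$ further, so that each $J\ne I$ falls into one of two cases. In the first case, $\varpi$ is a unit times an $m$-th power on $\fY_J$, with $m>1$. Then $\fY_J(\mO_K)$ is empty. In the second case, $\fY_J$ is smooth over $\mO_K$, and $\fY_{J,s}\to\fU_s$ is purely inseparable of degree $>1$. Its differential is then nowhere surjective. Fix $\bar u\in\fU(k)$. In the second case, the $\mO_K$-points of $\fY_J$ above $\bar u$ map into a proper affine subspace of the space of lifts of $\bar u$ to $\mO_K/\varpi^2$. As $k$ is infinite, some $u\in\fU(\mO_K)$ lifts to no $\fY_J$ with $J\neq I$. The decomposition group of a point $y$ above $u$ is then $I$.
\end{proof}

\begin{proposition}\label{prop:convergent}
Assume $k=\bar k$ and let $\L$ be de Rham. Then $\L$ is convergent if and only if it is semistable on $X_{K'}$ for some finite $K'/K$. This is the case if $\L$ is tamely semistable at every point of $X(K)$.
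\end{proposition}

\begin{proof}
If $\L$ is semistable on $X_{K'}$, it is convergent by (R4), because $F$-isocrystals are convergent.

Suppose that $\L$ is convergent, or tamely semistable on $X(K)$. Take the cover of Lemma \ref{lem:cover}. We claim that $I'$ acts trivially on the fiber $M$ of $\mE_\st(\L|_Y)$ at $\bar y$. In the first case, $M\otimes K'$ is the space of horizontal sections of $E$ on the residue polydisc of $\bar y$, and these sections come from $U_{K'}$. In the second case, $I=\Gal(K(y)/K)$ acts on $M=D_\st(\L|_y)$ through its tame quotient, and $I'$ is a $p$-group. This proves the claim.

Hence $I'$ acts trivially on all fibers, and $\L$ is semistable at every classical point of $U_{K'}$. By (R2) it is semistable over the image of $\fU_{\mO_{K'}}$ in $\fX_{\mO_{K'}}$, hence at the Shilov point, hence on $X_{K'}$.
\end{proof}

\begin{corollary}\label{cor:criterion}
A convergent local system which is crystalline (resp.\ semistable) at some $x_0\in X(K)$ is crystalline (resp.\ semistable). Moreover, conditions (1) and (2) of Theorem \ref{thm:connection} are equivalent.
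\end{corollary}

\begin{proof}
By \cite[Theorem 1.1]{DY}, it suffices to treat semistability. By (R2) we may replace $K$ by $\breve K$. Then $\L$ is semistable on $X_{K'}$ for a finite Galois extension $K'/K$. The group $\Gal(K'/K)$ acts trivially on the fiber of $\mE_\st(\L|_{X_{K'}})$ at $\bar x_0$, hence on every fiber. So $\L$ is semistable at all classical points of $X$, and (R2) applies. The last assertion now follows from Lemma \ref{lem:transfer} and (R4).
\end{proof}

\section{\large Growth of de Rham periods}\label{sec:growth}

In this section we construct norms on de Rham periods and prove a maximum principle for them. Here and in \S\ref{sec:curves}, $k$ is algebraically closed.

\subsection{Lattices in $B_\dR^+$}
Fix a homomorphism $\Q\to C^\times$, $c\mapsto\varpi^c$. It also determines elements $(\varpi^\flat)^c\in C^\flat$. Put $\Gamma=\Z_{(p)}$. The $\varpi^c$ with $c\in\Gamma$ generate the maximal tame extension $K^t$ of $K$. From now on, all exponents of $\varpi$, and all parameters defining closed discs and annuli, are taken in $\Gamma$.

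Let $S$ be a perfectoid $C$-algebra. Put $A=W(S^{\flat\circ})\otimes_{W(k)}\mO_K\subset B_\dR^+(S)$. The kernel of $\theta\colon A\to S^\circ$ is generated by $[\varpi^\flat]-\varpi$. Set
\[
\eta=\frac{[\varpi^\flat]}{\varpi}-1,\qquad \Lambda=\Big\{\sum_{i\ge0}b_i\eta^i : b_i\in A\Big\}\subset B_\dR^+(S).
\]
By Hensel's lemma,
\begin{equation}\label{eq:root}
[(\varpi^\flat)^c]=\varpi^c(1+\eta)^c\qquad(c\in\Gamma).
\end{equation}
As $(1+\eta)^c\in\Z_p[[\eta]]^\times$, the ring $\Lambda$ contains $\mO_{K^t}$. For $a\ge0$, put
\[
\eta_a=\eta/\varpi^a,\qquad \Lambda^a=\Big\{\sum_{i\ge0}b_i\eta_a^i : b_i\in\Lambda\Big\}.
\]
Let $\ft=\log[\varepsilon]$ be Fontaine's period. We embed $B_\st(S)=A_{\max}(S)[1/\ft][\log([p^\flat]/p)]$ in $B_\dR(S)$ as usual.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item We have $\theta(\Lambda^a)=S^\circ$ and $\Lambda^a\cap\Fil^i=\eta_a^i\Lambda^a$. The ring $\Lambda^a$ is closed for the filtration topology.
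\item If $y\in S^\flat$ and $y^\sharp\in\varpi^cS^\circ$, then $[y]\in\varpi^c\Lambda$. If $b\in A$ and $\theta(b)\in\varpi^cS^\circ$ with $0\le c\le1$, then $b\in\varpi^c\Lambda$.
\item We have $\ft\in p\Lambda$. There is a nonzero $P\in K[X]$ such that $\ft/P(\eta)\in\Lambda[1/p]^\times$.
\item For all $a>0$ we have $B_\st(S)\subset\Lambda^a[1/\ft]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $A\cap\Fil^1=\varpi\eta A$, we get $\Lambda\cap\Fil^1=\eta\Lambda$, and then $\Lambda^a\cap\Fil^1=\eta_a\Lambda^a$. The rest follows by induction on $i$.

(2) The first assertion follows from (\ref{eq:root}). For the second, write $b=[y]+\varpi b'$ with $b'\in A$.

(3) Put $b=[\varepsilon^{1/p}]-1$ and $\omega=([\varepsilon]-1)/b$. Let $Q$ be the minimal polynomial of $\varpi$ over $W(k)$. Each of $\omega$, $Q([\varpi^\flat])$ and $p-[p^\flat]$ generates the kernel of $\theta$ on $W(\mO_C^\flat)$. By (2), this kernel lies in $p\Lambda$. As $\omega\equiv b^{p-1}$ modulo $pA$, the element $b^{p-1}/p$ lies in $\Lambda$. It is a unit, because its image under $\theta$ is one. So $b\in\Lambda[1/p]^\times$. Also $[\varepsilon]-1\in p\Lambda$, so $\ft/([\varepsilon]-1)=\sum_{i\ge0}(1-[\varepsilon])^i/(i+1)$ lies in $\Lambda^\times$. Take $P(X)=Q(\varpi(1+X))$.

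(4) We have $\omega/p\in\Lambda$, and $\Lambda/\eta^n$ is $p$-adically complete. Hence $A_{\max}(S)\subset\Lambda$. Finally, $[p^\flat]/p\in1+\eta\Lambda$, so its logarithm lies in $\Lambda^a[1/p]$.
\end{proof}

The next lemma is essentially contained in \cite{Co}. We prove it in our normalization. The \emph{period matrix} of a de Rham representation $V$ expresses a $K$-basis of $D_\dR(V)$ in terms of a basis of $V$.

\begin{lemma}\label{lem:colmez}
Let $V$ be a de Rham representation of $\Gal(\bar K/K)$. If its period matrix has entries in $\Lambda^a[1/\ft]$ for all $a>0$, then $V$ is tamely semistable.
\end{lemma}

\begin{proof}
Take $S=C$, and let $F=\bar K\cap\bigcap_{a>0}\Lambda^a[1/\ft]$. This is a field containing $K^t$. We claim that $F=K^t$.

Let $\alpha$ be a uniformizer of a finite extension $F'\subset F$ of $K$. Write $\alpha-[\alpha^\flat]\equiv c\eta$ modulo $\Fil^2$, with $c\in C$. Given $a>0$, there is $N$ with $\ft^N\mO_K[\alpha]\subset\Lambda^a$. Then $\ft^N(\alpha-[\alpha^\flat])^j\in\eta_a^{N+j}\Lambda^a$ for all $j$. Taking leading terms shows that the powers of $c\varpi^a$ are bounded. As $a$ is arbitrary, $v(c)\ge0$.

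Let $Q$ be the Eisenstein polynomial of $\alpha$ over $K$. Then $Q([\alpha^\flat])$ generates $\varpi\eta A$, as one sees by mapping $A$ onto $W(k)\otimes_{W(k)}\mO_K=\mO_K$. The congruence
\[
0=Q(\alpha)\equiv Q([\alpha^\flat])+Q'(\alpha)c\eta\pmod{\Fil^2}
\]
gives $v(Q'(\alpha))\le1$. So the different of every finite subextension of $F/K$ has valuation at most $1$. The different of a wild extension has valuation at least $1$, and this becomes $>1$ after a nontrivial tame extension. The claim follows.

By the $p$-adic monodromy theorem, $V$ is potentially semistable. The matrix expressing a basis of $D_\dR(V)$ in a basis of $D_{\mathrm{pst}}(V)$ has entries in $\bar K$. By Lemma \ref{lem:lattice}(4), they lie in $F=K^t$. Hence wild inertia acts trivially on $D_{\mathrm{pst}}(V)$.
\end{proof}

\subsection{Lifts and period matrices}
Let $\L$ be a de Rham local system on a smooth rigid curve $X$ over $K$. In the rest of \S\S\ref{sec:growth}--\ref{sec:curves} we replace $\L$ by $\L\oplus\L^\vee$, and use bases made of a basis of the first summand and its dual basis. This affects neither our hypotheses nor the radii of convergence. The period matrices below, and their ratios, then have the form $\mathrm{diag}(M,{}^tM^{-1})$. So a bound for any of them is also a bound for its inverse.

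Let $U$ be a connected affinoid in $X_C$, defined over a finite extension of $K$, with an \'etale coordinate $t$ and a basis $\be$ of $E$. Its universal pro-finite \'etale cover $\widetilde U=\spa(S,S^\circ)$ is affinoid perfectoid, and
\[
\OB_\dR^+(\widetilde U)=B_\dR^+(S)[[t-\tau]]
\]
for any $\tau\in B_\dR^+(S)$ with $\theta(\tau)=t$; see \cite[Propositions 4.8 and 6.10]{Sch}. Let $\Pi$ be the matrix over $\OB_\dR(\widetilde U)$ which expresses $\be$ in a basis of $\L|_{\widetilde U}$.

Let $z\in U$ be a rank one point, and let $\Omega_z$ be a completed algebraic closure of its residue field. Specialize along a map $S\to\Omega_z$ above $z$. A \emph{lift at $z$} is a local $B_\dR^+(\Omega_z)$-algebra map
\[
\fs\colon B_\dR^+(\Omega_z)[[t-\tau]]\longrightarrow B_\dR^+(\Omega_z).
\]
For any \'etale coordinate $f$ at $z$, giving $\fs$ amounts to giving an element $\fs(f)\in\theta^{-1}(f(z))$. The matrix $\fs(\Pi)$ is independent of the map $S\to\Omega_z$, up to an invertible matrix over $\Z_p$. Since $\partial_t^i\Pi/i!=\Pi G_i$, two lifts at $z$ are related by
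\begin{equation}\label{eq:taylor}
\fs(\Pi)^{-1}\fs'(\Pi)=\sum_{i\ge0}\fs(G_i)\,\big(\fs'(t)-\fs(t)\big)^i .
\end{equation}
We will estimate this series by two observations.
\begin{enumerate}
\item[(E1)] Let $G=\sum a_jt^j$ have coefficients in a finite tame extension of $K$. Suppose that it converges on a disc $\{v(t)\ge s\}$, or a circle $\{v(t)=s\}$, containing $z$. If $\fs(t)\in\varpi^s\Lambda$, then $\fs(G)\in\varpi^c\Lambda$ with $c=\min_j(v(a_j)+js)$.
\item[(E2)] If $\fs(G_i)$ has entries in $\varpi^{-\rho'i-c}\Lambda$ for all $i$, and $\fs'(t)-\fs(t)\in\varpi^b\Lambda$, then (\ref{eq:taylor}) has entries in $\varpi^{-c}\Lambda^a$ for all $a\ge\max(0,\rho'-b)$.
\end{enumerate}
For (E1), note that $\fs(G)=\sum a_j\fs(t)^j$ by continuity, and that $\fs(t)/\varpi^s\in\Lambda^\times$ in the case of the circle. For (E2), note that $\fs'(t)-\fs(t)\in\varpi^b\eta\Lambda$ by Lemma \ref{lem:lattice}(1).

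\begin{definition}
A family of matrices over rings $B_\dR(\Omega_z)$ is \emph{$a$-bounded} if one power of $\ft$ takes all their entries into $\Lambda^a$. Let $f$ be an \'etale coordinate with $f(z)\ne0$. Let $\Pi_f(z)$ be the set of matrices $\fs(\Pi)$ with $\fs(f)=[f^\flat]$, where $f^\flat$ runs over the systems of $p$-power roots of $f(z)$. The \emph{growth rate} is
\[
\lambda_f(z)=\inf\{a>0:\Pi_f(z)\text{ is $a$-bounded}\}\in[0,\infty].
\]
\end{definition}

\begin{lemma}\label{lem:local}
Let $D=\{v(f)>r\}$ be an open disc in $X$, defined over a finite tame extension of $K$, with center $x=\{f=0\}$. Suppose that $E$ is trivial on $D$ and that $\L$ is tamely semistable at $x$. Then $\lambda_f=0$ at the Gauss point of $\{v(f)\ge s\}$, for every $s>r$.
\end{lemma}

\begin{proof}
Choose a finite tame $K_1/K$ over which $D$ is defined and $\L|_x$ is semistable. Let $\be'$ be the horizontal basis on $D$, defined over $K_1$, which extends a basis of $D_\st(\L|_x)$. By (E1), it suffices to bound the period matrix of $\be'$.

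The disc $\{v(f)\ge s\}$ lies in the circle $\{v(f-\varpi^{s'})=s'\}\subset D$, for $r<s'<s$. By (R5), $\L$ is horizontal semistable on this circle over a finite extension $K_2/K_1$. Let $M$ be its space of horizontal semistable periods. This is a $W(k)[1/p]$-vector space of horizontal sections of $E$, of dimension $\mathrm{rk}\,\L$. Specialization at $x$ identifies $M$ with $D_{\st,K_2}(\L|_x)=D_{\st,K_1}(\L|_x)$. So $\be'$ is a basis of $M$. Its period matrix therefore has entries in $B_\st(S)$, where $\spa(S,S^\circ)$ is the universal cover of the circle. Now apply Lemma \ref{lem:lattice}(4).
\end{proof}

\subsection{The maximum principle}
For $b\in B_\dR^+(\Omega_z)$ and $n\ge1$, put
\[
w_n^a(b)=\sup\{c\in\Gamma: b\in\varpi^c\Lambda^a+\Fil^n\}\in\R\cup\{\infty\}.
\]
Lemma \ref{lem:lattice}(2), applied to $y$ and $y^{-1}$, gives $w_n^a([y]b)=v(y^\sharp)+w_n^a(b)$ for $y\neq0$. Suppose that $f$ is an \'etale coordinate and a unit on $U$. Take $N$ so large that $\ft^N\Pi$ has entries in $\OB_\dR^+$, and set
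\begin{equation}\label{eq:u}
u(z)=u^a_{f,n}(z)=\sup_{M\in\Pi_f(z)}-w_n^a(\ft^NM).
\end{equation}

\begin{proposition}\label{prop:max}
Let $h_1,\dots,h_l$ be units on $U$ and $\alpha_1,\dots,\alpha_l\in\R$. The function $u(z)+\sum\alpha_iv_z(h_i)$ attains its supremum on the Shilov boundary $\partial U$.
\end{proposition}

\begin{proof}
We first claim that if $b\in B_\dR^+(S)$ lies in $\Lambda^a+\Fil^n$ at every point of $\widetilde U$ above $\partial U$, then it lies in $\Lambda^a(S)+\Fil^n$. The spectral norm of $S$ is the supremum over these points, since this holds on every finite \'etale cover of $U$. So $\theta(b)\in S^\circ$. Subtract a lift of $\theta(b)$ to $A$, and divide by $\eta_a$. By Lemma \ref{lem:lattice}(1), the result satisfies the hypothesis for $n-1$. The claim follows by induction.

By continuity, we may assume $\alpha_i\in\Z[1/p]$. Choose systems of roots $f^\flat,h_i^\flat\in S^\flat$. Let $M$ be the matrix over $B_\dR(S)$ obtained from $\Pi$ by the substitution $f\mapsto[f^\flat]$. Apply the claim to the entries of $\varpi^c\prod_i[h_i^\flat]^{-\alpha_i}\ft^NM$, for $c$ larger than the maximum of our function on $\partial U$. Every system of roots of $f(z)$ comes from some choice of $f^\flat\in S^\flat$. Hence the function is at most $c$ on $U$.
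\end{proof}

\begin{corollary}\label{cor:mean}
The following hold both for $u$ and for $\lambda_f$.
\begin{enumerate}
\item If $U$ is a closed annulus, the function is convex on the skeleton of $U$.
\item Let $c_0,\dots,c_e\in\mO_{K^t}$ have distinct reductions, let $\delta>0$, and let
\[
U=\{v(T)\ge-\delta,\ \ v(T-c_i)\le\delta\ \text{ for }0\le i\le e\}.
\]
The value at the Gauss point of $\{v(T)\ge0\}$ is at most the mean of the values at the $e+2$ points of $\partial U$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $u$, statement (1) follows from Proposition \ref{prop:max} on subannuli, with $h_1$ the coordinate of the annulus. In (2), the functions $\sum\alpha_iv(T-c_i)$ vanish at the Gauss point. Their values on $\partial U$ are arbitrary, subject to having sum zero. This gives (2) for $u$.

Each statement has the form $u(z)\le\sum m_iu(z_i)$, with $m_i>0$ and $\sum m_i=1$. Choose $a_i>\lambda_f(z_i)$ and $a>\sum m_ia_i$. Since $\Lambda^{a_i}\subset\varpi^{-a_in}\Lambda+\Fil^n$, for large $N$ we have $u^0_{f,n}(z_i)\le a_in$ for all $n$. So each entry $b$ of $\ft^N\Pi_f(z)$ is congruent modulo $\Fil^n$ to some $b_n\in\varpi^{-an}\Lambda$. Then $b_{n+1}-b_n\in\varpi^{-a}\eta_a^n\Lambda$, so $b\in\varpi^{-a}\Lambda^a$. Hence $\lambda_f(z)\le a$.
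\end{proof}

\section{\large Test points on curves}\label{sec:curves}

In this section we prove Theorem \ref{thm:curves}. Let $\mX$ be a smooth projective curve of genus $g$ over $\mO_K$, let $\L$ be de Rham on $X$, and put $\rho=\rho(\L)$. The bundle $E$ is algebraic. As $\mX$ is a regular surface, $E$ extends to a vector bundle $\mE$ on $\mX$, which we fix.

For a closed point $j\in\mX_s$, choose $t_j$ with $\fm_{\mX,j}=(\varpi,t_j)$. The residue disc is $D_j=\{v(t_j)>0\}$. For $s>0$, let $\zeta_{j,s}$ be the Gauss point of $\{v(t_j)\ge s\}$, and put $\zeta_{j,0}=\zeta$. Using $t_j$ and a basis of $\mE$ near $j$, define
\[
\rho_j(s)=\max\Big\{0,\ \limsup_{i\to\infty}\frac{-v_{\zeta_{j,s}}(G_i)}{i}\Big\}.
\]
The $G_i$ have entries in $\mO_K[[t_j]][1/p]$. So $\rho_j$ is convex and nonincreasing, and $\rho_j(0)=\rho$. The connection is trivial on the open disc of radius $|\varpi|^{\rho_j(s)}$ around any geometric point of $\{v(t_j)\ge s\}$. From (E1) and (E2) we obtain:
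\begin{enumerate}
\item[(E3)] Let $s>0$ and $\kappa\ge0$. Consider all pairs of lifts, at points of $\{v(t_j)\ge s\}$, with $\fs(t_j)\in\varpi^s\Lambda$ and $\fs'(t_j)-\fs(t_j)\in\varpi^{s+\kappa}\Lambda$. The matrices $\fs(\Pi)^{-1}\fs'(\Pi)$ form an $a$-bounded family for every $a>\max(0,\rho_j(s)-s-\kappa)$.
\end{enumerate}

\subsection{A bound for the slopes}
Choose an affine open $\mU\subset\mX$ meeting $\mX_s$, with a basis of $\mE$ and an \'etale coordinate $f\in\mO(\mU)^\times$. Let $G_i^f$ be the corresponding Taylor coefficients. Let $J$ be any finite set of closed points of $\mX_s$ containing $\mX_s-\mU_s$. For small $\delta>0$, the affinoid
\[
W_\delta=X-\bigcup_{j\in J}\{v(t_j)>\delta\}
\]
lies in $\mU_K$ and has Shilov boundary $\{\zeta_{j,\delta}\}_{j\in J}$. Let $m_j$ be the order of $d\bar f$ at $j$. Then $\sum_{j\in J}m_j=2g-2$.

\begin{lemma}\label{lem:coordinate}
There is a constant $c$ such that, for all small $\delta>0$ and all $j\in J$,
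\[
\limsup_{i\to\infty}\frac{-v_{\zeta_{j,\delta}}(G_i^f)}{i}\le m_j\delta+\max(\rho_j(\delta),c\delta).
\]
\end{lemma}

\begin{proof}
Let $z=\zeta_{j,\delta}$, and let $n_j$ be the order of $\bar f$ at $j$. For small $\delta$ we have $v_z(\partial_{t_j}f)=m_j\delta$ and $v_z(\partial_{t_j}^if/i!)\ge(n_j-i)\delta$. Take $c\ge\max_j\max(1,m_j-n_j+2)$, and put $s=\max(\rho_j(\delta),c\delta)$. On the disc $\{v(t_j-t_j(z))>s\}$ over $\Omega_z$, the linear term of the Taylor series of $f-f(z)$ dominates. So $f$ maps this disc isomorphically onto an open disc of radius $|\varpi|^{s+m_j\delta}$. The disc lies in $W_\delta$, and $E$ is trivial on it. The inequality follows.
\end{proof}

The next bound is known in the theory of $p$-adic differential equations; see the survey \cite{Ke}.

\begin{proposition}\label{prop:slopes}
If $\rho>0$, then $\sum_{j\in J}(\rho-\rho_j(\delta))\le(2g-2)\delta$ for all small $\delta>0$.
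\end{proposition}

\begin{proof}
Let $G\in\mO(\mU_K)$ have $v_\zeta(G)=0$. The function $s\mapsto v_{\zeta_{j,s}}(G)$ is concave on $[0,\delta]$, and its initial slope is the order of $\bar G$ at $j$. These orders have sum $\le0$, since $\bar G$ is regular outside $J$. So for any nonzero $G\in\mO(\mU_K)$, the mean of the $v_{\zeta_{j,\delta}}(G)$ is at most $v_\zeta(G)$. Apply this to the entries of $G_i^f$, and use Lemma \ref{lem:coordinate}. We get
\[
\sum_{j\in J}\big(\rho-\max(\rho_j(\delta),c\delta)\big)\le(2g-2)\delta .
\]
For small $\delta$ all terms are nonnegative, so each is $O(\delta)$. As $\rho>0$, each maximum then equals $\rho_j(\delta)$.
\end{proof}

\subsection{Propagation of bounds}
Call a lift $\fs$ at $z$ \emph{integral} if $\fs(t)\in A$ for an \'etale coordinate $t$ of $\mX/\mO_K$ at the specialization of $z$. Since $A$ is complete along $\ker\theta$, an integral lift sends the whole local ring of $\mX$ into $A$. So the notion does not depend on $t$. For integral lifts, we compute $\Pi$ in local bases of $\mE$. Put
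\[
\beta=\inf\{a>0:\ \text{the $\fs(\Pi)$, for all integral lifts at all points, form an $a$-bounded family}\}.
\]
Then $\lambda_{t_j}\le\beta$ on $D_j-\{t_j=0\}$. Properness gives a converse.

\begin{proposition}\label{prop:harnack}
Let $z_0$ be the Gauss point of a disc $\{v(t_j-y)\ge s\}\subset D_j$, where $y\in K^t$. Then
\[
\beta\le\max(\rho-1,\lambda_{t_j}(z_0)).
\]
\end{proposition}

\begin{proof}
Fix $a>\max(\rho-1,\lambda_{t_j}(z_0))$ and a large $N$. Let $u_n(z)$ be the supremum of $-w_n^a(\ft^N\fs(\Pi))$ over the integral lifts at $z$. We must bound $u_n(z)$ from above. All terms $O(1)$ are independent of $n$ and $z$.

\emph{Step 1.} Cover $\mX_s$ by finitely many affine formal charts, each with a basis of $\mE$ and an \'etale coordinate $t$ which is a unit. Two integral lifts satisfy $\fs'(t)-\fs(t)\in\varpi\Lambda$, and $\fs(G_i)$ has entries in $\varpi^{v_\zeta(G_i)}A$. As $a+1>\rho$, (E2) shows that the values of $w_n^a(\ft^N\fs(\Pi))$ for two integral lifts differ by $O(1)$. In particular $u_n<\infty$ and $u_n(z_0)\le O(1)$. Also $u_n=u^a_{t,n}+O(1)$ on each chart. The Shilov boundary of each chart is $\{\zeta\}$, so Proposition \ref{prop:max} gives
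\begin{equation}\label{eq:upper}
u_n(z)\le u_n(\zeta)+O(1)\qquad\text{for all }z .
\end{equation}
It remains to bound $u_n(\zeta)$, which we may assume to be finite.

\emph{Step 2.} We claim that, for each fixed small $\delta$, we have $u^a_{f,n}=u_n+O(1)$ at $\zeta$ and at the points of $\partial W_\delta$. At $\zeta$, the lifts $f\mapsto[f^\flat]$ are integral. At $z=\zeta_{j',\delta}$, with $j'\in J$, we compare them with an integral lift $\fs\colon t_{j'}\mapsto[t_{j'}^\flat]$.

Write $f=F_1/F_2$, where $F_1,F_2\in\mO_{\mX,j'}$ are not divisible by $\varpi$. Then $v_z(F_i)=O(\delta)$. Given $f^\flat$, choose systems of roots with $F_1^\flat=f^\flat F_2^\flat$. Since $\fs(F_i)-[F_i^\flat]\in\varpi\eta A$, we have $\fs(F_i)/[F_i^\flat]\in1+\varpi^{1-O(\delta)}\eta\Lambda$. Therefore $[f^\flat]-\fs(f)\in\varpi^{1-O(\delta)}\Lambda$. By Lemma \ref{lem:coordinate} and (E1), $\fs(G_i^f)$ has entries in $\varpi^{-\rho'i-O(1)}\Lambda$ for any $\rho'>\rho+O(\delta)$. As $a>\rho-1$, (E2) applies to the coordinate $f$ once $\delta$ is small. The change of basis between $\mU$ and a neighborhood of $j'$ is bounded by (E1). This proves the claim.

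\emph{Step 3.} We may assume $j\in J$. By Riemann--Roch, for large $m$ there is a function $h$ on $\mX$, with poles only along the section $t_j=0$ through $j$, such that $h$ and $\bar h$ have poles of order exactly $m$ and $\bar h$ vanishes on $J-\{j\}$. Add the other zeros of $\bar h$ to $J$. Then fix $\delta<\min(s,v(y))$ small enough for Step 2, and so small that $h$ is a unit on $W_\delta$. We have $v(h)=0$ at $\zeta$, $v(h)=-m\delta$ at $\zeta_{j,\delta}$, and $v(h)\ge\delta$ at the other boundary points. Proposition \ref{prop:max}, Step 2 and (\ref{eq:upper}) give, for all $\alpha\ge0$,
\[
u_n(\zeta)\le\max\big(u_n(\zeta_{j,\delta})+\alpha m\delta,\ u_n(\zeta)-\alpha\delta\big)+c_1,
\]
with $c_1$ independent of $n$ and $\alpha$. Taking $\alpha\delta>c_1$, we obtain
\begin{equation}\label{eq:lower}
u_n(\zeta)\le u_n(\zeta_{j,\delta})+O(1).
\end{equation}

\emph{Step 4.} Choose $0<\delta'<\delta$. Apply Corollary \ref{cor:mean}(1) to the annulus $\{\delta'\le v(t_j-y)\le s\}$ and the unit coordinate $1+t_j$. With $\gamma=(\delta-\delta')/(s-\delta')\in(0,1)$, it gives
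\[
u_n(\zeta_{j,\delta})\le\gamma\,u_n(z_0)+(1-\gamma)\,u_n(\zeta_{j,\delta'})+O(1).
\]
Together with (\ref{eq:upper}) and (\ref{eq:lower}), this yields $\gamma\,u_n(\zeta)\le O(1)$.
\end{proof}

\begin{corollary}\label{cor:gap}
Suppose that $\L$ is tamely semistable at $x\in D_j(K^t)$, and let $0<d\le v(t_j(x))$. Then
\[
\beta\le\max\big(0,\ \rho-1,\ \rho_j(d)-d\big).
\]
If the right side is zero, then $\rho=0$. In particular, if $\L$ is tamely semistable at a point of $X(K)$ and $\rho\le1$, then $\rho=0$.
\end{corollary}

\begin{proof}
Put $r=\max(0,\rho_j(d)-d)$ and $f_x=(t_j-t_j(x))/\varpi^d$. The connection is trivial on $\{v(f_x)>r\}$. Let $z_0$ be the Gauss point of $\{v(f_x)\ge s\}$ for some $s>r$. By Lemma \ref{lem:local}, $\lambda_{f_x}(z_0)=0$. The lifts attached to $f_x$ and to $t_j$ both send $t_j$ into $\varpi^d\Lambda$. So $\lambda_{t_j}(z_0)\le r$ by (E3), and Proposition \ref{prop:harnack} gives the inequality.

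Suppose that $\beta=0$. For $y\in X(K)$, evaluation at $y$ is an integral lift $\fs$, and $\fs(\Pi)$ is the period matrix of $\L|_y$ by (R1). By Lemma \ref{lem:colmez}, $\L$ is tamely semistable at every such $y$. So $\rho=0$ by Proposition \ref{prop:convergent}. For the last assertion, take $d=1$.
\end{proof}

\subsection{The contribution of a ramified point}

\begin{proposition}\label{prop:key}
Assume $\rho>0$. Suppose that $\L$ is tamely semistable at $x\in D_j(K^t)$, and that $d=v(t_j(x))$ satisfies $d<1$ and $d\in\Z_{(p)}^\times$. Then, for all $0<\delta_0<d$,
\[
\frac{\rho-\rho_j(\delta_0)}{\delta_0}\ \ge\ \frac1d-1 .
\]
\end{proposition}

\begin{proof}
Write $t=t_j$ and $\zeta_s=\zeta_{j,s}$. Let $\sigma$ be the left side, and suppose that $\sigma+1<1/d$. Put $r=\rho_j(d)-d$. By convexity,
\[
r\ge\rho-(\sigma+1)d>\rho-1,\qquad \rho_j(d-\delta)\le\rho_j(d)+\sigma\delta\quad(0\le\delta\le d-\delta_0).
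\]
If $r\le0$, then $\rho=0$ by Corollary \ref{cor:gap}. So $r>0$, and the same corollary gives $\beta\le r$.

Put $T=t/\varpi^d$, and let $e$ be the denominator of $d$. Then $e\ge1/d>\sigma+1$. The Galois group of $K^t/K$ multiplies $\varpi^d$ by all $e$-th roots of unity. So $x$ has conjugates $x_1,\dots,x_e$ for which the $c_i=T(x_i)$ have distinct nonzero reductions. The local system is tamely semistable at each $x_i$. Put $c_0=0$.

\emph{Step 1: the two directions along the segment.} At $\zeta_s$, the lifts $t\mapsto[t^\flat]$ and $t\mapsto\varpi^d[T^\flat]$ both lie in $\varpi^s\Lambda$. By (E3),
\begin{equation}\label{eq:tT}
\max\big(\lambda_T(\zeta_s),\rho_j(s)-s\big)=\max\big(\lambda_t(\zeta_s),\rho_j(s)-s\big).
\end{equation}
Since $\lambda_t\le\beta\le r$, for small $\delta>0$ we get
\begin{equation}\label{eq:two}
\lambda_T(\zeta_{d-\delta})\le r+(\sigma+1)\delta,\qquad\lambda_T(\zeta_{d+\delta})\le r .
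\end{equation}

\emph{Step 2: the directions of the conjugates.} Fix $1\le i\le e$, and put $f_i=T-c_i$. Let $z_{i,s}$ be the Gauss point of $\{v(f_i)\ge s\}$, so that $z_{i,0}=\zeta_d$. Comparing with $\lambda_t$ by (E3), we have $\lambda_{f_i}(z_{i,0})\le r$. The connection is trivial on $\{v(f_i)>r\}$, so $\lambda_{f_i}(z_{i,s})=0$ for all $s>r$ by Lemma \ref{lem:local}. Convexity gives $\lambda_{f_i}(z_{i,\delta})\le r-\delta$ for $0<\delta<r$.

Let $c_i'\in W(k)$ have the same reduction as $c_i$, and take $\delta\le\min(1,v(c_i-c_i'))$. At $z_{i,\delta}$, the lifts of $T$ attached to $f_i$ and to $T$ differ by
\[
[f_i^\flat]+(c_i-c_i')+(c_i'-[T^\flat]).
\]
Each term lies in $\varpi^\delta\Lambda$, by Lemma \ref{lem:lattice}(2). So (E3), with $s=d$ and $\kappa=\delta$, gives
\begin{equation}\label{eq:conj}
\lambda_T(z_{i,\delta})\le r-\delta\qquad(1\le i\le e).
\end{equation}

\emph{Step 3: both growth rates are less than $r$.} Fix a small $\delta$. By Corollary \ref{cor:mean}(2), (\ref{eq:two}) and (\ref{eq:conj}),
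\[
\lambda_T(\zeta_d)\le r+\frac{(\sigma+1-e)\,\delta}{e+2}<r .
\]
By convexity and (\ref{eq:two}), also $\lambda_T(\zeta_{d+\delta'})<r$ for $0<\delta'<\delta$. As $\rho_j(d+\delta')-d-\delta'\le r-\delta'$, equation (\ref{eq:tT}) gives $\lambda_t(\zeta_{d+\delta'})<r$. Since $\rho-1<r$, Proposition \ref{prop:harnack} now gives $\beta<r$. So there is $0<a<r$ such that $\Pi_T(\zeta_d)$ and $\Pi_t(\zeta_d)$ are both $a$-bounded.

\emph{Step 4: the connection converges too far.} Let $z=\zeta_d$. Choose $T^\flat$, and put $t^\flat=(\varpi^\flat)^dT^\flat$. Let $\fs$ and $\fs'$ be the lifts with $\fs(T)=[T^\flat]$ and $\fs'(t)=[t^\flat]$. By (\ref{eq:root}), $\fs'(t)=\fs(t)(1+\eta)^d$. Consider the formal series
\[
Y(X)=\sum_{i\ge0}t^iG_i\,\big((1+X)^d-1\big)^i,
\]
whose coefficients are matrices over $\mO_K[[t]][1/p]$. By (\ref{eq:taylor}), applying $\fs$ to the coefficients and setting $X=\eta$ gives $\fs(\Pi)^{-1}\fs'(\Pi)$. This matrix is $a$-bounded. So by Lemma \ref{lem:lattice}(3) there are $N$ and $c$ such that, writing $P(X)^NY(X)=\sum Z_iX^i$, the matrix $\sum\fs(Z_i)\eta^i$ has entries in $\varpi^{-c}\Lambda^a$.

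We show by induction that $v_z(Z_i)\ge-c-ai$. If this holds for the indices below $i$, then the corresponding terms lie in $\varpi^{-c}\Lambda^a$ by (E1). The sum of the remaining terms then lies in $\varpi^{-c}\eta_a^i\Lambda^a$. Dividing by $\eta^i$ and applying $\theta$ gives the bound for $i$.

Thus $Y(X)$, with its coefficients evaluated at $z$, is meromorphic on $\{v(X)>a\}$. Because $d\in\Z_p^\times$, the map $X\mapsto h=t(z)((1+X)^d-1)$ is an isomorphism from this disc onto $\{v(h)>a+d\}$. So $Y=\sum G_i(z)h^i$ is meromorphic on the latter disc. It satisfies $dY/dh=Y\,G_1(t(z)+h)$, and this equation has no singularity there. Hence $Y$ has no poles. This means that $\rho_j(d)\le a+d<r+d$, contradicting the definition of $r$.
\end{proof}

We can now prove a more precise form of Theorem \ref{thm:curves}. Here $k$ is again any perfect field.

\begin{theorem}\label{thm:curves2}
Let $\Sigma$ be as in Theorem \ref{thm:curves}. Every local system which is tamely semistable at the points of $\Sigma$ is convergent.
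\end{theorem}

\begin{proof}
The local system is de Rham by (R1). Pass to $\breve K$. Each $x\in\Sigma$ gives $[k(\bar x):k]$ points with distinct specializations and the same $e$ and $\mu$. So we may assume $k=\bar k$. For $x\in\Sigma$ with specialization $j$, we have $\mu(x)/e(x)=\min(1,v(t_j(x)))$, and this number lies in $\Z_{(p)}^\times$.

Suppose that $\rho>0$, and let $J$ contain the specializations of $\Sigma$. For small $\delta$,
\[
\rho-\rho_j(\delta)\ge\big(e(x)/\mu(x)-1\big)\,\delta .
\]
This is clear if $e(x)=\mu(x)$, and is Proposition \ref{prop:key} otherwise. The other points of $J$ contribute nonnegative terms to the sum in Proposition \ref{prop:slopes}. That proposition then contradicts (\ref{eq:count}).
\end{proof}

Theorem \ref{thm:curves} follows by applying Corollary \ref{cor:criterion} over $K(x_0)$.

\section{\large Test points in higher dimension}\label{sec:higher}

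In this section we reduce the remaining results to curves. Let $\mX$ be smooth and projective over $\mO_K$, with geometrically connected fibers of dimension $m\ge1$. The case $m=0$ is trivial.

\subsection{Reduction to curves}
A \emph{complete intersection curve} in $\mX$ is a smooth relative curve $\mC=\{F_1=\dots=F_{m-1}=0\}$ cut out by $m-1$ hypersurfaces. Its fibers are geometrically connected. By Bertini's theorem, such curves exist after a finite unramified extension of $K$. They can be chosen to pass through a given point of $\mX(\mO_K)$; see \cite[\S5.1]{DY}. For a related Lefschetz theorem in the setting of Fontaine--Faltings modules, see \cite{KYZ}.

\begin{proposition}\label{prop:lefschetz}
Let $\L$ be de Rham on $X$. If $\L$ is convergent on a complete intersection curve $\mC$, then $\L$ is convergent.
\end{proposition}

\begin{proof}
We may assume $k=\bar k$. Choose $P\in\mC(\mO_K)$, and a linear form $\ell$ which vanishes on $P$ but not at some closed point $y\in\mC_s$. Let $K'/K$ be finite and $0\ne c\in\fm_{K'}$. Over $\mathfrak B=\spf\mO_{K'}\langle b_1,\dots,b_{m-1}\rangle$, consider the family
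\[
\mathfrak Z=\{F_i=c\,b_i\,\ell^{\deg F_i}\ \text{ for all }i\}\subset\mX\times\mathfrak B .
\]
This is a smooth proper family of curves, with special fiber $\mC_s\times\mathbb A^{m-1}$ and with the constant section $P$. Let $Z\to B$ be its generic fiber.

Let $E_1$ be the pullback of $E$ to $Z$. By hypothesis, $E|_{\mC_K}$ is the realization of a convergent isocrystal on $\mC_s$ \cite{Og}. Pull this isocrystal back to $\mC_s\times\mathbb A^{m-1}$, and let $E_2$ be its realization on $Z$. Then $E_1$ and $E_2$ are integrable connections which agree on the fiber over $b=0$. Both are trivial along the section $P$.

The relative de Rham cohomology sheaves of $\mathcal Hom(E_2,E_1)$ on $B$ are coherent and carry Gauss--Manin connections. So they are locally free and commute with base change. Evaluation along $P$ embeds the sheaf in degree zero horizontally into a trivial connection, so that sheaf is a trivial connection. Hence the identity map over $b=0$ extends to a horizontal map $E_2\to E_1$ on $Z$. It is an isomorphism, because $Z$ is connected.

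Now $E_2$ is trivial on the tube of $\{y\}\times\mathbb A^{m-1}$. The functions $F_i/\ell^{\deg F_i}$ are part of a coordinate system on the residue polydisc of $y$ in $X$. The tube maps isomorphically onto the region where all of them have absolute value $\le|c|$. So the formal solutions of $E$ at the origin converge on this region. Letting $|c|\to1$ shows that $E$ is trivial on the residue polydisc. We conclude by Lemma \ref{lem:transfer}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a finite unramified $K_1/K$ and a complete intersection curve $\mC$ over $\mO_{K_1}$ which has a section. Let $g$ be its genus, and let $t$ be a parameter along the section. Take $e\ge\max(1,2g)$ prime to $p$. Let $x$ be the image in $X$ of the point $t=\varpi^{1/e}$ in the residue disc of the section.

Suppose that $\L$ is tamely semistable at $x$. Then it is de Rham by (R1), convergent on $\mC$ by Theorem \ref{thm:curves2}, and convergent by Proposition \ref{prop:lefschetz}. Corollary \ref{cor:criterion} over $K(x_0)$ gives (2). Part (1) is the case $x_0=x$.
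\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connection}]
The equivalence of (1) and (2) is Corollary \ref{cor:criterion}, and (1) implies $\rho(\L)=0$. Assume (3). Over $\breve K$, choose a complete intersection curve through $x_0$. The restriction of $\L$ to it still has $\rho\le1$, so it is convergent by Corollary \ref{cor:gap}. Now (1) follows from Proposition \ref{prop:lefschetz} and Corollary \ref{cor:criterion}.

Recall that $v(i!)=|i|\,v(p)/(p-1)+O(\log|i|)$. If (4) holds, the matrices $i!\,G_i$ are bounded at $\zeta$, so $\rho(\L)\le v(p)/(p-1)\le1$. Conversely, suppose $\rho(\L)=0$. Then the $i!\,G_i$ are bounded at $\zeta$. Let $\mE$ be a reflexive extension of $E$ to $\mX$. The sheaf generated by $\mE$ under the vector fields on $\mX$ lies in $\varpi^{-c}\mE$ for some $c$, so it is coherent. This gives (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pi1}]
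Both groups in (1) lie in the kernel, as $\mX$ is proper. Conversely, let $\pi\colon Y\to X$ be a finite Galois \'etale cover on which they act trivially. Then $\pi_*\Z_p$ is tamely semistable at $x$ and crystalline at $x_0$. By Theorem \ref{thm:main}(2), it is crystalline at all closed points. A crystalline representation with finite image is unramified. So $\pi$ is unramified at the generic point of $\mX_s$, by \cite[\S2]{KS}. By Zariski--Nagata purity it extends to an \'etale cover of $\mX$. This proves (1).

For (2), apply (1) to the $l$-adic Tate module for some $l\ne p$, which is tame at $x$ and unramified at $x_0$. Then use the N\'eron--Ogg--Shafarevich criterion.
\end{proof}

\section{\large Sharpness}\label{sec:examples}

We end with the examples announced in the introduction, taking $k=\bar k$ for simplicity. The first two build on the cover $[p]$ of an elliptic curve, which is used in \cite[Remark 5.11]{DY} following an idea of Lawrence and Li.

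Let $\mA$ be an elliptic curve over $\mO_K$ whose $p$-torsion points are $K$-rational. For $y\in\mA(K)$, let $\mathbb M_y$ be the direct image of $\Z_p$ under $z\mapsto pz+y$ on $\mA_K$. Its stalk at $y$ is the trivial representation.

We claim that $\mathbb M_y$ is not convergent. Otherwise it would be semistable, hence unramified, at all points of $\mA(K')$ for some finite $K'/K$. This would give $\mA(K')=p\mA(K')$. Take a point of the formal group whose parameter is a uniformizer of $K'$, and write it as $pz$. After subtracting a $p$-torsion point, we may assume that $z$ lies in the formal group. But then the parameter of $pz$ lies in $\fm_{K'}^2$, a contradiction.

\begin{example}[The bound $2g$ is optimal]
Let $g\ge1$, put $e=2g-1$, and assume $p\nmid2e$. There is a smooth connected cover $\phi\colon\mX\to\mA$ of degree $e$, totally ramified along the zero section and \'etale elsewhere. For $g=1$, take the identity. For $g\ge2$, the dihedral group of order $2e$, acting on $e$ letters, has two generators whose commutator is an $e$-cycle. Its order is prime to $p$, so Grothendieck's specialization theorem gives the cover.

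By Riemann--Hurwitz, $X$ has genus $g$. Let $y$ be the point of the formal group with parameter $\varpi$. Its preimage is a single point $x$, given locally by $t^e=\varpi$. So $x$ has regular closure and $e(x)=2g-1$, and the two sides of (\ref{eq:count}) are equal for $\Sigma=\{x\}$. The local system $\phi^*\mathbb M_y$ is trivial at $x$. It is not convergent, because $\phi$ is an isomorphism on a general residue disc. Hence it is not semistable on $X_{K'}$ for any finite $K'/K$.
\end{example}

\begin{example}[The condition at $p$ is needed]
Suppose that $\mA_s$ is ordinary. Let $z$ be the point with formal parameter $\varpi^{1/e}$, where $e>p$ is prime to $p$. The parameter of $x=pz$ has valuation $p/e$. So $K(x)=K(z)$, $e(x)=e$ and $\mu(x)=p$, and (\ref{eq:count}) holds for $\Sigma=\{x\}$. But $\mathbb M_0$ is trivial at $x$ and is not convergent.
\end{example}

\begin{example}[Properness is needed]
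Assume that $K$ contains the $p$-th roots of unity. Let $\Sigma$ be any finite set of classical points of the closed unit disc. Choose a monic $F\in\mO_K[t]$ which vanishes on $\Sigma$ and satisfies $\bar F'\ne0$. Let $\L$ be the direct image of $\Z_p$ from the cover $y^p=1+\varpi F(t)$. It is trivial at every point of $\Sigma$.

Suppose that $\L$ is semistable over a finite extension $K'$. We may assume that $\pi=\varpi^{1/p}$ lies in $\fm_{K'}^2$. For each $c\in\mO_{K'}$, the cover has a $K'$-point above $c$. Writing $y=1+\pi z$, we find that $z\in\mO_{K'}$ and $F(c)\equiv z^p$ modulo $\fm_{K'}^2$. So $F(c)$ modulo $\fm_{K'}^2$ depends only on the reduction of $c$. This contradicts $\bar F'\ne0$.
\end{example}

\begin{thebibliography}{DLMS}

\bibitem[Co]{Co} P. Colmez, \emph{Conducteur d'Artin d'une repr\'esentation de de Rham}, Ast\'erisque \textbf{319} (2008), 187--212.

\bibitem[DMY]{DMY} H. Diao, Y. S. Moon, and Z. Yao, \emph{A $p$-adic monodromy theorem for curves}, arXiv:2609.11106.

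\bibitem[DY]{DY} H. Diao and Z. Yao, \emph{Monodromy and rigidity of crystalline local systems}, arXiv:2509.19813.

\bibitem[Du]{Du} H. Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem[DLMS]{DLMS} H. Du, T. Liu, Y. S. Moon, and K. Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv preprint (2024).

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto, and F. Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies \textbf{133}, Princeton University Press, 1994.

\bibitem[Ep]{Epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973), 235--249.

\bibitem[GY]{GY} H. Guo and Z. Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

\bibitem[Ke]{Ke} K. S. Kedlaya, \emph{Convergence polygons for connections on nonarchimedean curves}, in Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016.

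\bibitem[KS]{KS} M. Kerz and A. Schmidt, \emph{On different notions of tameness in arithmetic geometry}, Math. Ann. \textbf{346} (2010), 641--668.

\bibitem[KYZ]{KYZ} R. Krishnamoorthy, J. Yang, and K. Zuo, \emph{A Lefschetz theorem for crystalline representations}, arXiv:2003.08906.

\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017), 291--343.

\bibitem[Og]{Og} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. \textbf{51} (1984), 765--850.

\bibitem[Oh]{Oh} S. Ohkubo, \emph{The $p$-adic monodromy theorem in the imperfect residue field case}, Algebra Number Theory \textbf{7} (2013), 1977--2037.

\bibitem[Sc]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1; corrigendum, \textbf{4} (2016), e6.

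\bibitem[Sh]{Sh} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. \textbf{158} (2022); arXiv:2003.10951.

\end{thebibliography}

\end{document}
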